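# Pairwise independent joinings of distally simple ℤᵈ-actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weakly mixing 2-simple ℤᵈ-action is simple of all orders, and that a mixing ℤᵈ-action of positive local rank is mixing of all orders. Both results follow from a structure theorem: for a weakly mixing, 2-fold distally simple ℤᵈ-action, the only obstruction to the triviality of pairwise independent self-joinings is algebraic.

## 1. Results

Let $X=(X,\mu,T)$ be a nontrivial measure-preserving action of $G=\mathbb Z^d$ on a standard probability space.

- $X$ is **PID**, or *tensor simple*, if every pairwise independent self-joining, of any order, is the product measure.
- $X$ is **2-simple** if every non-product ergodic 2-fold self-joining is the graph of an automorphism. A weakly mixing system is **simple of all orders** if it is 2-simple and PID [JR].
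- $X$ is **2-distally simple (2-DS)** if every non-product ergodic 2-fold self-joining is a distal extension of each coordinate. This class, due to del Junco and Lemańczyk, contains the 2-simple and the 2-quasi-simple systems.
- $X$ has **local rank at least $\beta>0$** if there are towers $U_j=\bigsqcup_{g\in F_j}T^gE_j$ with $\mu(U_j)\to\beta$, where the $F_j$ are boxes whose sides all tend to infinity, such that for every measurable $A$ the set $A\cap U_j$ differs from a union of levels by measure $o(1)$.

### Previous results

Whether 2-simplicity implies simplicity of all orders is a question going back to del Junco and Rudolph [JR]. For $d=1$, Glasner, Host and Rudolph [GHR] proved that 3-simplicity suffices and that a counterexample must be mixing. Host [H] proved PID for weakly mixing transformations with singular spectrum. Ryzhikov and Thouvenot [RT] proved PID for weakly mixing 2-quasi-simple *flows*.

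Ryzhikov's dissertation [R] proves PID for the following discrete-time systems:

- mixing ℤᵈ-actions of local rank greater than $2^{-d}$ (Theorems 4.2.1 and 4.3.1), and mixing transformations of finite rank;
- ℤᵈ-actions of positive local rank that satisfy a weak form of threefold mixing (Theorem 4.4.1);
- threefold mixing transformations with 2-fold minimal self-joinings (Theorem 2.3.1);
- weakly mixing 3-quasi-simple transformations (§2.2).

See [R′] for the situation in July 2026. In September 2026, OpenAI [O] proved that every mixing *transformation* is mixing of all orders. With [R], this gives PID for transformations with 2-fold minimal self-joinings and for mixing transformations of positive local rank. It does not settle the question about 2-simple systems, and its analogue for $d\ge2$ is false [L]. We do not use [O].

### New results

Affine actions on compact groups always carry Haar measure.

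**Theorem A.** *A weakly mixing 2-DS ℤᵈ-action is PID if and only if its restriction to each finite-index subgroup $H$ is disjoint from every affine $H$-action on a compact metrizable abelian group.*

**Theorem B.** *Let $X$ be a weakly mixing 2-DS ℤᵈ-action.*

1. *If $d=1$, then $X$ is PID.*
2. *If, for some $D$, every non-product ergodic 2-fold self-joining is at most $D$-to-one over each coordinate, then $X$ is PID. In particular, for every $d$, weakly mixing 2-simple actions are simple of all orders.*
3. *If $X$ is mixing, then it is mixing of all orders.*

**Theorem C.** *Every mixing ℤᵈ-action of positive local rank is PID and mixing of all orders.*

Theorem C lowers Ryzhikov's threshold from $2^{-d}$ to $0$. It and Theorem B(3) are new for $d\ge2$. Theorems B(1) and B(2) are new already for a single transformation. Theorem B(2) fails for noncommutative groups [R, Theorem 2.4.2].

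I do not decide whether the algebraic obstruction in Theorem A actually occurs for $d\geq 2$, or whether every weakly mixing transformation of zero entropy is PID.

**Sources of the method.** The induced joinings and the use of Bessel's inequality in §3 come from [R, §2.3]. We use them to produce a measure-theoretic version of the Zilber–Hrushovski group configuration. Sections 4 and 5 adapt ideas from the group configuration theorem [P, Chapter 5] and from Reineke's theorem that minimal groups are abelian. No model theory is needed. The proof in [O] also extracts a group of unimodular functions from operator identities, but it starts from a failure of multiple mixing rather than from an arbitrary joining.

## 2. Closure and points

In §§2–6, $X$ is weakly mixing and 2-DS. We identify a factor with its invariant σ-algebra and with its quotient space. We write $B\perp_A C$ for conditional independence over $A$.

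We use these standard facts about ergodic systems from Furstenberg–Zimmer theory ([Z]; [G, Chapters 9–10]).

**(F1)** A factor $A$ of $\Omega$ has a largest distal extension $\operatorname{cl}(A)$ in $\Omega$. The operation $\operatorname{cl}$ is monotone and idempotent. The factor $A$ is *closed*, meaning $A=\operatorname{cl}(A)$, exactly when $\Omega$ is relatively weakly mixing over $A$. We write $B\preceq A$ for $B\subset\operatorname{cl}(A)$. This holds exactly when $A\vee B$ is distal over $A$, so it depends only on the joint law of $A$ and $B$.

**(F2)** If $B$ is relatively weakly mixing over $A$ and $C$ is an ergodic extension of $A$, then $B\times_AC$ is ergodic and relatively weakly mixing over $C$. Relative weak mixing over $A$ passes to intermediate extensions and to finite relative products.

**(F3)** In an ergodic system, a relatively weakly mixing extension of $A$ and a distal extension of $A$ are independent over $A$.

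To *amalgamate* countably many ergodic systems over a common factor means to take a typical ergodic component of their relative product. The result is an ergodic extension of each of them.

**Lemma 1.** *Let $B,C\supset W$ be factors of an ergodic system, with $B\perp_WC$ and $C$ relatively weakly mixing over $W$. Then $\operatorname{cl}(B)\perp_WC$. If $W$ is closed, then $\operatorname{cl}(B)\perp_W\operatorname{cl}(C)$.*

*Proof.* By (F2) and (F3), $(B\vee C)\perp_B\operatorname{cl}(B)$. Hence $E(f\mid\operatorname{cl}B)=E(f\mid B)=E(f\mid W)$ for $f\in L^2(C)$. If $W$ is closed, repeat the argument with the two sides exchanged. ∎

In particular, a weakly mixing factor independent of $B$ is independent of $\operatorname{cl}(B)$.

A **point** of an ergodic system $\Omega$ is a factor map $x:\Omega\to X$. We also write $x$ for the factor it generates.

**Lemma 2.** *For a point $x$ and a factor $A$, exactly one of $x\perp A$ and $x\preceq A$ holds.*

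*Proof.* They are incompatible by Lemma 1. Suppose $x$ is not independent of $A$. We may replace $A$ by its closure. The two copies $x',x''$ of $x$ in the ergodic system $\Omega\times_A\Omega$ are then not independent, so $x''\preceq x'$. The first copy of $\Omega$ is closed by (F2), so it contains $x''$. Since $x''$ is also independent of that copy over $A$, it is $A$-measurable. ∎

Lemma 2 gives the exchange property. If $x\perp A$ and $x\preceq A\vee y$, then $y\preceq A\vee x$, since otherwise $A,x,y$ would be mutually independent.

Thus, for each factor $W$, the relation $x\preceq W\vee x_1\vee\dots\vee x_n$ defines a matroid on the points. A finite family is independent in this matroid exactly when its members and $W$ are mutually independent. In particular, non-independence of two points is an equivalence relation, which we denote by $x\sim y$.

**Lemma 3.**

*(a) For $F\in L^2(\Omega)$ and $\varepsilon>0$, the points $x$ with $\|E(F\mid x)-EF\|_2\ge\varepsilon$ lie in finitely many $\sim$-classes.*

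*(b) If $Y_1,Y_2$ are independent weakly mixing factors, then every point is independent of at least one of them.*

*Proof.* Inequivalent points have orthogonal spaces of mean-zero functions, so (a) is Bessel's inequality. For (b), a point not independent of $Y_1$ lies in $\operatorname{cl}(Y_1)$, which is independent of $Y_2$. ∎

These lemmas also apply to any finite-index subgroup $H$, because $X$ remains weakly mixing and 2-DS under $H$. Indeed, a non-product $H$-ergodic self-joining is obtained by conditioning its $G$-average on an $H$-invariant set. That average is ergodic and non-product, and a distal tower remains distal under such conditioning.

## 3. A tetrahedron

A **line** is a triple of points that are pairwise independent but not mutually independent. Each point of a line lies in the closure of the other two.

A **tetrahedron** consists of an ergodic system $\Omega$, a closed factor $W$, and six points $x_{ij}=x_{ji}$ indexed by the edges of the complete graph on $\{0,1,2,3\}$, such that:

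- the three edges of each triangle form a line;
- $W,x_{01},x_{02},x_{03}$ are mutually independent.

Any three edges that do not form a triangle span all six points. So they and $W$ are mutually independent as well.

**Proposition 4.** *If $X$ is not PID, there is a tetrahedron.*

*Proof.* By weak mixing, choose $g_m\in G$ with $T^{g_m}\to0$ weakly on mean-zero functions.

*Step 1: induced lines.* Let $\nu$ be an ergodic, pairwise independent, non-product joining $(x,y,z)$ of $X,X,Z$, for some system $Z$. There are bounded real mean-zero functions $a,f$ with
$$q=E_\nu(a(x)f(y)\mid z)\ne0.$$

Define an invariant law $\eta_m$ as follows. Sample $x$ and $z$ independently. Then sample $y$ from $\nu(\cdot\mid x,z)$ and, independently, $y'$ from $\nu(\cdot\mid T^{g_m}x,z)$. Put $F(x,z)=a(x)E_\nu(f(y)\mid x,z)$. Then
$$E_{\eta_m}\big[a(x)a(T^{g_m}x)f(y)f(y')\big]=\iint F(x,z)F(T^{g_m}x,z)\,dx\,dz\longrightarrow\|q\|_2^2 .$$

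Let $\varphi_m$ be $a\cdot(a\circ T^{g_m})$ minus its mean. That mean tends to $0$. So for large $m$ there is an ergodic component $\lambda_m$ of $\eta_m$ in which $(x,y,z)$ and $(T^{g_m}x,y',z)$ both have law $\nu$, and
$$E_{\lambda_m}[\varphi_m(x)f(y)f(y')]\ge\|q\|_2^2/2. \tag{1}$$

Under $\lambda_m$ we have $x\perp y$ and $x\perp y'$. If $y'\preceq y$, Lemma 1 would give $x\perp y\vee y'$, contradicting (1). Thus $(x,y,y')$ is a line.

Since $X$ is not PID, some ergodic system has pairwise independent points that are not mutually independent. A minimal dependent subfamily $x_1,\dots,x_n$ gives a joining $\nu$ as above, with $Z=X^{n-2}$. Hence a line exists. From now on let $\nu$ be the law of a line, and apply the construction again with $Z=X$.

*Step 2: a limit.* Amalgamate the $\lambda_m$ over $(y,y')$, and call their other coordinates $x_m,z_m$. By (1) and Lemma 3(a), infinitely many $x_m$ are equivalent to a single point $s=x_{m_0}$. For these $m$, Lemma 1 gives
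$$y\perp(x_m,T^{g_m}x_m,s).$$

Take a limit, along these $m$, of the laws of $(x_m,T^{g_m}x_m,s,y,y',z_m)$. It is a self-joining $(x,x',s,y,y',z)$ in which:

- $(x,y,z)$ and $(x',y',z)$ have law $\nu$;
- $(s,y,y')$ has the law of a fixed line;
- $x\perp x'$ and $y\perp(x,x',s)$.

Almost every ergodic component retains these properties. For the last independence, this uses the fact that the product of $X$ with an ergodic system is ergodic. Fix such a component.

The points $x,x',y$ are independent and span all six points. Therefore $s\preceq x\vee x'$, since otherwise $x,x',s,y$ would be four independent points.

If $s\sim x$, then $x,y$ would span $y'$ and $z$, and hence $x'$. If $s\sim x'$, then $x',y$ would span $y'$, then $z$, then $x$. Both are impossible, so $(x,x',s)$ is a line. Set
$$x_{01}=x,\quad x_{12}=y,\quad x_{02}=z,\quad x_{03}=x',\quad x_{23}=y',\quad x_{13}=s,$$
and let $W$ be the closure of the trivial factor. By Lemma 1, $W$ is independent of the independent triple $(x,z,x')$. ∎

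For a tetrahedron put $A_{ij}=\operatorname{cl}(W\vee x_{ij})$. Whenever $\{i,j,k,l\}=\{0,1,2,3\}$, we have
$$A_{ij}\perp_WA_{ik}, \tag{2}$$
$$A_{ik}\vee A_{jk}\ \perp_{A_{ij}}\ A_{il}\vee A_{jl}. \tag{3}$$

Relation (2) follows directly from Lemma 1. For (3), that lemma first shows that $A_{ij},x_{ik},x_{il}$ are mutually independent. Now apply it over $A_{ij}$ to $A_{ij}\vee x_{ik}$ and $A_{ij}\vee x_{il}$.

## 4. Enlarging the tetrahedron

An *enlargement* replaces $\Omega$ by an ergodic extension and $W$ by a larger closed factor, in such a way that the same six points still form a tetrahedron.

Call the flag $(ij|k)$ **sharp** if the following holds in every ergodic extension of $\Omega$: any point having the same joint law with $A_{ik}\vee A_{jk}$ as $x_{ij}$ is equivalent to $x_{ij}$. Sharpness persists under enlargement, because the algebras $A_{ij}$ only grow.

**Lemma 5.** *There is an enlargement in which all twelve flags are sharp.*

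*Proof.* By symmetry and persistence, it suffices to treat $(12|0)$. Let $L=\operatorname{cl}(W\vee x_{01}\vee x_{02})$, which contains $x_{12}$. In $\Omega\times_L\Omega$, denote the second copy of $x_{i3}$ by $x_{i4}$.

The factors $L,x_{03},x_{04}$ are mutually independent. By Lemma 1, the new base $\operatorname{cl}(W\vee x_{04})$ therefore gives an enlargement. The new $A_{01}$ contains $x_{14}$, and the new $A_{02}$ contains $x_{24}$.

Suppose $\tilde x$ has the same joint law with the new $A_{01}\vee A_{02}$ as $x_{12}$. Then both points lie in $\operatorname{cl}(x_{01}\vee x_{02})$ and in $\operatorname{cl}(x_{14}\vee x_{24})$. If they were independent, exchange would show that they span $x_{01},x_{02},x_{14}$. These three points are independent, so this is impossible. ∎

**Lemma 6.** *If $(ij|k)$ is sharp, the conditional expectations onto $A_{ij}$ and onto $Z=A_{ik}\vee A_{jk}$ commute.*

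*Proof.* Take a typical ergodic component of $\Omega\times_Z\Omega$, and mark the two copies by one and two primes. Sharpness gives $x'_{ij}\sim x''_{ij}$. Hence $A'_{ij}\vee A''_{ij}$ is distal over each of $A'_{ij}$ and $A''_{ij}$. Since $A_{ij}$ is closed in $\Omega$, (F3) gives, for $F\in L^2(Z)$,
$$E(F\mid A_{ij})'=E(F\mid A'_{ij}\vee A''_{ij})=E(F\mid A_{ij})''.$$

So the two copies of $E(F\mid A_{ij})$ agree almost everywhere on $\Omega\times_Z\Omega$, which means that this function is $Z$-measurable. An orthogonal projection that preserves $L^2(Z)$ commutes with the projection onto $L^2(Z)$. ∎

The action of $G$ moves the fibres over $W$. We next realise $T$ by maps that preserve each fibre.

**Lemma 7.** *After a further enlargement, there are a finitely generated group $\Delta$, a measure-preserving action of $\Delta$ on $\Omega$ commuting with $G$, and a homomorphism $\pi:\Delta\to G$ with finite-index image, such that:*

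- *$\Delta$ acts trivially on $W$ and preserves $A_{01},A_{02},A_{12}$;*
- *$x_{02}\circ\delta=T^{\pi(\delta)}x_{02}$ for all $\delta\in\Delta$.*

*Proof.* Let $e_1,\dots,e_d$ be the standard basis of $G$. On $W\vee x_{01}\vee x_{02}=W\times X\times X$, let $\theta_i$ be the measure-algebra automorphism induced by $\mathrm{Id}\times T^{e_i}\times T^{e_i}$. We extend these by a back-and-forth construction, starting from $(\Omega_0,W_0)=(\Omega,W)$.

At stage $n$, the factor $W_n$ is closed in $\Omega_n$. Each $\theta_i$ is an equivariant isomorphism between factors of $\Omega_n$ containing $W_n$, and is the identity on $W_n$.

Choose one of the maps $\theta_i^{\pm1}$. Amalgamating two copies of $\Omega_n$ along it extends it to an embedding of all of $\Omega_n$ into an ergodic extension $\Omega_{n+1}$. Let $W_{n+1}$ be the closure of $W_n$ in $\Omega_{n+1}$. By (F3), each of the two copies of $\Omega_n$ is independent of $W_{n+1}$ over $W_n$. Thus all our partial isomorphisms extend by the identity on $W_{n+1}$.

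Choose each $\theta_i^{\pm1}$ infinitely often and pass to the inverse limit. The $\theta_i$ become automorphisms fixing $W_\infty=\bigvee W_n$. In the limit, $\operatorname{cl}(W_0)=\operatorname{cl}(W_n)$ for all $n$. If $f\in L^2(\operatorname{cl}W_0)$, then (F3) gives $E(f\mid\Omega_n)=E(f\mid W_n)$, so $f$ is $W_\infty$-measurable. Hence $W_\infty=\operatorname{cl}(W_0)$, and by Lemma 1 we have an enlargement.

The free group $\Phi$ on $d$ generators now acts. If $\pi:\Phi\to G$ is the abelianisation, then $x_{0j}\circ\delta=T^{\pi(\delta)}x_{0j}$ for $j=1,2$. Consequently all the triples
$$(x_{01},\ x_{02},\ T^{-\pi(\delta)}x_{12}\circ\delta),\qquad\delta\in\Phi,$$
have the law of the same line. By Lemma 3(a), the $\sim$-class of $x_{12}$ has a finite $\Phi$-orbit. Its stabiliser $\Delta$ has finite index in $\Phi$ and has the required properties. ∎

## 5. The group

We identify the dual of $\mathbb T^H$ with $\mathbb Z[H]$, so that $u^g$ corresponds to the coordinate function $\chi_g$. For an ideal $\mathfrak p$, let $K_{\mathfrak p}\subset\mathbb T^H$ be its annihilator.

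**Proposition 8.** *Suppose $X$ is not PID. Then there are a finite-index subgroup $H\le G$, a prime ideal $\mathfrak p\subset\mathbb Z[H]$, a shift-invariant coset $Y$ of $K_{\mathfrak p}$ with its Haar measure, and an $H$-joining $\lambda$ of $X$ and $Y$, such that*
$$c_0:=\int h(x)\chi_0(y)\,d\lambda\ne0$$
*for some bounded real mean-zero function $h$.*

The proof occupies this section. Fix a tetrahedron satisfying Lemmas 5 and 7.

### 5.1. Random isomorphisms

Put
$$A=A_{01},\qquad B=A_{12}\cap(A\vee A_{02}),\qquad C=A_{02}\cap(A\vee A_{12}).$$

By Lemma 6, $E(\alpha\zeta\mid A\vee A_{12})=\alpha E(\zeta\mid C)$ for $\alpha\in L^\infty(A)$ and $\zeta\in L^2(A_{02})$. So this conditional expectation maps $L^2(A\vee A_{02})$ into $L^2(A\vee C)$. It fixes $L^2(B)$, and hence $B\subset A\vee C$. By symmetry and (2),
$$A\times_WB=A\vee B=A\vee C=A\times_WC.$$

Thus almost every $t\in A$, lying over $w\in W$, determines an isomorphism of fibre probability spaces $\rho_t:B_w\to C_w$. This family is measurable, and it is equivariant under both $G$ and $\Delta$.

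We identify a measure isomorphism $k$ with the unitary operator $f\mapsto f\circ k^{-1}$. We write $\Theta$ for the projection onto constants and $E_w$ for expectation in the fibre over $w$.

Given $w$, choose $t_1,t_1',t_2,t_2',\dots$ independently in $A_w$, and put $k_i=\rho_{t_i}\rho_{t_i'}^{-1}$. A **word** is a finite product of the $k_i^{\pm1}$ and of elements of $\Delta$. It is a random automorphism of $C_w$.

**Lemma 9.** *For almost every $w$, every word $c$ either satisfies $E_wc=\Theta$ or is almost surely constant.*

*Proof.* There are countably many words, so fix one. Let $Z$ be the relative product over $W$ of one copy of $C$, with coordinate $p$, and the finitely many copies of $A$ used by $c$. By (F2), $Z$ is ergodic. The maps $p$ and $cp$ give two copies $C',C''$ of $C$ over $W$, and $C'$ is closed in $Z$.

Amalgamate $Z$ with a copy of $A_{02}$ over $C''$, and let $x''$ be the resulting copy of $x_{02}$. Then $C''\preceq W\vee x''$.

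If $x''\preceq C'$, then $C''\preceq C'$. By (F1) this also holds in $Z$, so $C''\subset C'$. Thus $cp$ is a function of $p$, and $c$ is constant in almost every fibre.

Otherwise $x''\perp C'$, so $(W\vee x'')\perp_WC'$. Lemma 1 gives $C''\perp_WC'$, which says that $E_wc=\Theta$. ∎

### 5.2. A finite-dimensional invariant space

Since $x_{02}\preceq x_{01}\vee x_{13}\vee x_{23}$, there are bounded real functions $h,a,f,\varphi$, with $\int h\,d\mu=0$, such that
$$E_w[h(x_{02})\,a(x_{01})\,f(x_{13})\,\varphi(x_{23})]\ne0 \tag{4}$$
for a set of $w$ of positive measure. We regard these four functions as functions on $\Omega$.

Relations (2) and (3), Lemma 6 and the equivariance under $\Delta$ each amount to countably many identities. They therefore hold in almost every fibre. Also, $x_{02}$ has law $\mu$ in almost every fibre. **Fix one $w$ satisfying all these statements, together with (4) and Lemma 9.** For the rest of this section we work in its fibre.

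Let $\kappa$ be the law of $k_1$ in the Polish group $\operatorname{Aut}(C_w)$. Its support contains the identity. Let $\mathcal K$ be the closed group generated by this support.

By equivariance, conjugation by $\Delta$ preserves $\kappa$ and $\mathcal K$. Independence of $B_w$ and $C_w$ gives $\int\rho_t\,dt=\Theta$, and therefore
$$\int k\,d\kappa(k)=\Theta. \tag{5}$$
In particular, $\mathcal K$-invariant functions are constant.

**Lemma 10.** *There is a finite-dimensional irreducible $\mathcal K$-invariant space $V\subset L^2(C_w)$, consisting of mean-zero functions, that is not orthogonal to $h$.*

*Proof.* Let $\mathcal H_{ij}$ be the $L^2$-space of $A_{ij}$ in the fibre. For $t\in A_w$, define $P_t:\mathcal H_{12}\to\mathcal H_{02}$ and $Q_t:\mathcal H_{13}\to\mathcal H_{03}$ by
$$P_t\xi=E_w(\xi\mid A\vee A_{02})(t,\cdot),\qquad Q_t\xi=E_w(\xi\mid A\vee A_{03})(t,\cdot).$$

By Lemma 6, $P_t=\rho_tE_B$, where $E_B$ is conditional expectation onto $B_w$. The same argument for the triangle $013$ shows that $Q_t$ is a partial isometry whose range does not depend on $t$. So $Q_tQ_t^*$ is almost surely constant.

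Define $S:\mathcal H_{13}\to\mathcal H_{12}$ and $S':\mathcal H_{03}\to\mathcal H_{02}$ by
$$S\xi=E_w(\varphi\xi\mid A_{12}),\qquad S'\xi=E_w(\varphi\xi\mid A_{02}).$$
By (2) these are integral operators with bounded kernels, so they are compact.

Take bounded real functions $\alpha\in\mathcal H_{01}$, $\xi\in\mathcal H_{13}$ and $\zeta\in\mathcal H_{02}$. Applying (3) over $A_{12}$ and over $A_{03}$ gives, respectively, the two equalities
$$\int\alpha(t)\langle P_tS\xi,\zeta\rangle\,dt=E_w[\alpha\,\xi\,\varphi\,\zeta]=\int\alpha(t)\langle S'Q_t\xi,\zeta\rangle\,dt. \tag{6}$$
Hence $P_tS=S'Q_t$ almost surely. The positive compact operator
$$M=P_tSS^*P_t^*=S'Q_tQ_t^*S'^*$$
is therefore independent of $t$.

The range of $M$ lies in $L^2(C_w)$, and on that space $M=\rho_t(E_BSS^*E_B)\rho_t^{-1}$. So $M$ commutes with almost every $\rho_t\rho_{t'}^{-1}$, and hence with $\mathcal K$.

By (4) and (6), $\langle Mh,h\rangle=\|S^*P_t^*h\|^2>0$. Thus some eigenspace of $M$ with positive eigenvalue is not orthogonal to $h$. Project it onto the mean-zero functions and take a suitable irreducible summand. ∎

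### 5.3. Commutativity

**Lemma 11.** *The group $\mathcal K$ is abelian.*

*Proof.* Let $\overline{\mathcal K}$ be the closure of the image of $\mathcal K$ in $U(V)$. The support of the image of $\kappa$ contains the identity and generates a dense subgroup. By the Kawada–Itô theorem [KI], its convolution powers converge to Haar measure on $\overline{\mathcal K}$. Schur's lemma gives
$$\iint\operatorname{tr}(aba^{-1}b^{-1})\,da\,db=\frac1{\dim V}\int|\operatorname{tr}b|^2\,db=\frac1{\dim V}>0.$$

Since $\Theta$ vanishes on $V$, the commutator word $[k_1\cdots k_n,\ k_{n+1}\cdots k_{2n}]$ does not have mean $\Theta$ when $n$ is large. By Lemma 9 and continuity, it is constant on $(\operatorname{supp}\kappa)^{2n}$, and so it equals the identity there. Setting all variables except $k_1$ and $k_{n+1}$ equal to the identity proves the lemma. ∎

Consequently $V$ is spanned by a common eigenfunction $\chi$ of $\mathcal K$, with $E_w[h\chi]\ne0$. By (5) we may normalise so that $|\chi|=1$.

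Let $\Gamma$ be the group of unimodular common eigenfunctions of $\mathcal K$, modulo constants. By (5), distinct classes have distinct eigenvalues, so they are orthogonal. Since $\Delta$ normalises $\mathcal K$, the group $\Gamma$ is a $\mathbb Z[\Delta]$-module.

**Lemma 12.** *Each element of $\mathbb Z[\Delta]$ acts on $\Gamma$ either injectively or as zero.*

*Proof.* Let $r=\sum n_i\delta_i$, and consider the word $c(k)=\prod(\delta_i^{-1}k\delta_i)^{n_i}$. For an eigenfunction $\psi$, the eigenvalue of $k$ on $r\psi=\prod(\delta_i\psi)^{n_i}$ equals the eigenvalue of $c(k)$ on $\psi$.

Suppose $r\psi$ is constant for some nonconstant $\psi$. Then $c(k)\psi=\psi$ for all $k\in\mathcal K$, so $E_wc\ne\Theta$. By Lemma 9 and continuity, $c$ is the identity on $\operatorname{supp}\kappa$. Hence $r\psi'$ is $\mathcal K$-invariant, and therefore constant, for every $\psi'$. ∎

### 5.4. Proof of Proposition 8

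Let $N=\ker(\pi|_\Delta)$. This group fixes $h$, so all $N$-translates of $\chi$ have the same nonzero inner product with $h$. By Bessel's inequality, the class of $\chi$ in $\Gamma$ has a finite $N$-orbit. Let $N_0$ be its stabiliser in $N$.

Lemma 12, applied to $n-1$ for $n\in N_0$, shows that $N_0$ is the kernel of the action of $N$ on $\Gamma$. It is therefore normal in $\Delta$. Moreover, $N_0$ fixes the function $\chi$ itself, because $E_w[h\chi]\neq0$.

The finitely generated group $\Delta/N_0$ has its commutator subgroup inside the finite group $N/N_0$. Each generator thus has a finite conjugacy class, so the centre has finite index. Choose a torsion-free finite-index subgroup of the centre. The map $\pi$ sends it isomorphically onto a finite-index subgroup $H\le G$.

For $g\in H$, let $\delta_g\in\Delta$ represent the corresponding element, and put $\chi_g=\chi\circ\delta_g$. Then
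$$\chi_g\circ\delta_{g'}=\chi_{g+g'},\qquad x_{02}\circ\delta_{g'}=T^{g'}x_{02}.$$
So the joint law $\lambda$ of $x_{02}$ and $(\chi_g)_{g\in H}$ is $H$-invariant.

Let $\mathfrak p$ be the set of $\sum r_gu^g\in\mathbb Z[H]$ for which $\prod\chi_g^{r_g}$ is constant. It is a proper ideal, and it is prime by Lemma 12. Every other monomial in the $\chi_g$ has mean zero. Hence the law of $(\chi_g)$ is Haar measure on a coset of $K_{\mathfrak p}$, and this coset is shift-invariant. ∎

## 6. Proofs of Theorems A and B

### Theorem A

Proposition 8 gives one direction.

Conversely, suppose $X$ has a non-product $H$-joining with an affine action on a compact abelian group $K$. Let $J:L^2(X)\to L^2(K)$ be its Markov operator, and choose a bounded real mean-zero $h$ with $Jh\ne0$.

Sample $(k_1,\dots,k_4)$ from Haar measure on $\{k_1-k_2+k_3-k_4=0\}$. Then sample each $x_i$ independently from the conditional law given $k_i$. This is a pairwise independent $H$-self-joining $\nu$ of $X$, and for every $g\in G$,
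$$\int(h\circ T^g)^{\otimes4}\,d\nu=\sum_{\gamma\in\widehat K}\big|\widehat{J(h\circ T^g)}(\gamma)\big|^4.$$
The right side is nonnegative, and it is positive for $g=0$. Averaging $\nu$ over $G/H$ therefore gives a non-product pairwise independent $G$-self-joining. ∎

For Theorem B, suppose $X$ is not PID and take the data of Proposition 8. Let $R=\mathbb Z[H]/\mathfrak p$, the integral domain dual to $K_{\mathfrak p}$. We note that:

**(∗)** If $u^g=1$ in $R$, then $E_\lambda(\chi_0\mid x)$ is a nonzero mean-zero eigenfunction of $T^g$.

### Theorem B(1)

Let $d=1$. If $X$ had positive entropy, Sinai's factor theorem would give two independent nontrivial Bernoulli factors. This contradicts Lemma 3(b) for the identity point of $X$. So $X$ has zero entropy.

By (∗) and weak mixing, $u^g\ne1$ for $g\ne0$. Since $R$ is a domain, the shift on $K_{\mathfrak p}$ is ergodic. An ergodic automorphism of a compact metrizable abelian group has completely positive entropy [Ro]. It is therefore disjoint from the zero-entropy system $X\times X$ [G, Chapter 18].

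Now take independent samples $(x,y)$ and $(x',y')$ from $\lambda$. Then $(x,x',y/y')$ is a joining of $X\times X$ with $K_{\mathfrak p}$, and
$$E[h(x)h(x')\chi_0(y/y')]=|c_0|^2\ne0.$$
This is a contradiction. ∎

### Theorem B(2)

Let $\eta$ be a 2-fold self-joining that is invariant and ergodic under some finite-index subgroup. Its $m$ distinct $G$-translates are mutually singular, and their average is $G$-ergodic.

If this average is the product measure, then $m=1$. Otherwise $m\le D$, because the conditional measures of the translates over almost every $x\in X$ are mutually singular. In either case $\eta$ is invariant under $G_0=D!\,G$. By ergodic decomposition, every Markov operator on $L^2(X)$ that commutes with a finite-index subgroup commutes with $G_0$.

Elements with finite $H$-orbit are dense in $K_{\mathfrak p}$. Indeed, $R$ is a finitely generated domain, so its maximal ideals have finite index and intersect in zero. Their annihilators are finite invariant subgroups, which together generate a dense subgroup.

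Let $J:L^2(X)\to L^2(Y)$ be the Markov operator of $\lambda$, and let $\tau_k$ be translation by $k\in K_{\mathfrak p}$. If $k$ has finite orbit, then $J^*\tau_kJ$ commutes with a finite-index subgroup, and hence with $G_0$. By density it commutes with $G_0$ for every $k$. Thus
$$\langle\tau_kJT^gh,JT^gh\rangle=\langle\tau_kJh,Jh\rangle\qquad(g\in G_0,\ k\in K_{\mathfrak p}).$$
Comparing Fourier coefficients in $k$ gives $|\langle T^gh,J^*\chi_0\rangle|=|c_0|$ for all $g\in G_0$. This contradicts weak mixing. ∎

### Theorem B(3)

A mixing PID system is mixing of all orders, since every limit of off-diagonal joinings with diverging time differences is pairwise independent. So we may again assume the data of Proposition 8.

By (∗) and mixing, $u^g\ne1$ for $g\ne0$. Since $R$ is a domain, $K_{\mathfrak p}$ is mixing. Correlations of characters on $Y$ and on $K_{\mathfrak p}$ have equal absolute values, so the two systems have the same orders of mixing.

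*The ring $R$ has characteristic zero.* Suppose it has characteristic $p$. Its fraction field $L$ is infinite and finitely generated, so some $v=u^g$ is transcendental over $\mathbb F_p$. Fix an integer $n>\|h\|_\infty/|c_0|$. The field $L$ has a discrete valuation that is nonzero at $v$. Hence, for large $j$, none of $v,\dots,v^{n-1}$ lies in the subfield $L^{p^j}$.

Put $H'=p^jH$. For $0\le i<n$, let $Y_i$ be the $H'$-factor of $Y$ generated by $\chi_{ig}$. Its characters lie in $v^iL^{p^j}$, and these additive groups meet pairwise in zero. So the $Y_i$ are pairwise independent mixing factors.

We have $\int h(T^{ig}x)\chi_{ig}(y)\,d\lambda=c_0$. Hence, for each $i$, the $H'$-ergodic components of $\lambda$ in which $x$ is not independent of $Y_i$ have total weight at least $|c_0|/\|h\|_\infty>1/n$. Two of these sets of components must overlap in positive weight. This contradicts Lemma 3(b) for $H'$.

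Thus $R$ is torsion-free and $K_{\mathfrak p}$ is connected. Schmidt and Ward [SW] proved that a mixing ℤᵈ-action by automorphisms of a compact connected abelian group is mixing of all orders. So $Y$ is mixing of all orders.

*Transfer to $X$.* Replace $\lambda$ by a non-product ergodic component, so that $x\preceq y$. Consider any limit of the laws of $r$ translates of $(x,y)$ by elements of $H$ with diverging differences. In almost every ergodic component of this limit, each $(x_i,y_i)$ has law $\lambda$ and $y_1,\dots,y_r$ are independent.

Since $x_i$ is not independent of $y_i$, Lemma 3(b) shows that it is independent of $(y_1,\dots,y_{i-1})$. By Lemma 1 it is then independent of $(x_1,\dots,x_{i-1})$. So $X$ is mixing of all orders under $H$. Passing to subsequences with fixed cosets of $H$ gives the same for $G$. ∎

## 7. Proof of Theorem C

By Theorem B it suffices to prove the next lemma. It is essentially [R, Theorem 3.3.3], which is written out there for flows; see also King [K]. We include a proof for completeness.

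**Lemma 13.** *If $X$ is mixing with local rank at least $\beta>0$, then every non-product ergodic 2-fold self-joining $\lambda$ is at most $\lfloor1/\beta\rfloor$-to-one over each coordinate.*

*Proof.* Disintegrate $\lambda$ over its second coordinate $y$. By ergodicity, the measures $\lambda_y$ are almost surely uniform on $D$ atoms, or almost surely non-atomic. In the latter case put $D=\infty$. The self-joining $\eta=\int\lambda_y\times\lambda_y\,d\mu(y)$ gives mass $1/D$ to the diagonal.

Pass to a subsequence along which $1_{U_j\times U_j}$ converges weakly in $L^2(\eta)$, say to $\psi$. The towers are asymptotically invariant, so $\eta_\infty=\psi\eta$ is invariant. Its total mass is $\lim\int\lambda_y(U_j)^2\,d\mu\ge\beta^2$.

For $v\in F_j-F_j$, put $c_j(v)=\eta(E_j\times T^vE_j)/\mu(E_j)$. The sum of these numbers over any translate of $F_j$ is at most $1$, so $\sum_vc_j(v)\le2^d$. If $A,A'$ are unions of levels, invariance of $\eta$ gives
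$$\eta(A\times A')\le\sum_vc_j(v)\,\mu(T^vA\cap A').$$

Pass to a subsequence with $c_j(v)\to c(v)$ for every $v$. Approximating by unions of levels and using mixing, we obtain
$$\eta_\infty\le\sum_vc(v)\mu_v+2^d\,\mu\times\mu,$$
where $\mu_v$ is the graph joining of $T^v$. The measures $\mu_v$ and $\mu\times\mu$ are ergodic, so
$$\eta_\infty=\sum_va_v\mu_v+b\,\mu\times\mu$$
for some nonnegative coefficients. Evaluating on the diagonal gives $a_0=\beta/D$.

Suppose $a_v>0$ for some $v\ne0$. Then $\lambda_y$ and $T^v\lambda_y$ share an atom with positive probability. The ergodic measures $\lambda$ and $(T^v\times\mathrm{Id})\lambda$ therefore coincide. Since $T^v$ is ergodic, $\lambda$ is the product measure, a contradiction. So $a_v=0$ for $v\neq0$.

Suppose $D=\infty$. Then for every bounded real mean-zero $f$,
$$\|E_\lambda((f1_{U_j})(x)\mid y)\|_2^2\longrightarrow\int f\otimes f\,d\eta_\infty=0.$$
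By ergodicity $1_{U_j}\to\beta$ weakly, so $E_\lambda(f(x)\mid y)=0$. Again $\lambda$ would be the product measure.

Hence $\lambda$ is finite-to-one over $y$, and by symmetry over $x$. Then $\eta$ is finite-to-one, so it is singular to $\mu\times\mu$, and $b=0$. We conclude that $\beta/D\ge\beta^2$, that is, $D\le1/\beta$. ∎
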